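# The Gaussian Scaling Law of Reed–Muller Codes on the Binary Symmetric Channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Reed–Muller (RM) codes of length $N$ and rate bounded away from 0 and 1, used over the binary symmetric channel (BSC) with maximum-likelihood decoding. We prove that the block error probability, centered at the crossover probability where it equals $1/2$, converges to the Gaussian curve of a random code. The transition therefore has the optimal width $\Theta(N^{-1/2})$ and the optimal constant. The best earlier result was the width bound $N^{-1/2+o(1)}$, with no limit law.

The main step is an all-or-nothing theorem: near capacity, two samples of the noise from the posterior distribution are either equal or as far apart as independent noise vectors. We place the center of the transition within $o(1/\sqrt{\log N})$ of the Shannon limit. We do not place it within $o(N^{-1/2})$, which is the one further statement needed for the normal approximation.

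## I. Introduction

### A. Reed–Muller Codes

The code $\mathrm{RM}(r,m)$ has length $N=2^m$ and consists of the polynomials of degree at most $r$ on $\mathbb F_2^m$. Its rate is $R(r,m)=\mathbb P(\mathrm{Bin}(m,1/2)\le r)$, its minimum distance is $2^{m-r}$, and its dual is $\mathrm{RM}(m-r-1,m)$. It is invariant under invertible affine maps. Its restriction to an $n$-dimensional affine subspace is $\mathrm{RM}(r,n)$. We call the degree-$r$ part of a codeword its *top form*.

Throughout, $r=r_m$ is such that $R=R(r,m)\in[R_0,1-R_0]$ for a fixed $R_0>0$.

### B. Decoding on the BSC

A uniform word $X$ of a linear code $\mathcal C$ is sent over $\mathrm{BSC}(p)$, and $Y=X+z$ is received. The noise $z$ has the product Bernoulli law $\pi_p$. The decoder learns the coset $z+\mathcal C$. Maximum-likelihood (ML) decoding succeeds when $z$ is the *leader* of this coset, a fixed word of least weight in it. We write $P_e(p)$ for the block error probability of $\mathrm{RM}(r,m)$. It is continuous and nondecreasing on $[0,1/2]$.

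A *replica* $z'$ is an independent sample from the conditional law of the noise given its coset. The pair $(z,z')$ is exchangeable, and $z+z'\in\mathcal C$.

Let $h$ be the binary entropy function and $\Phi$ the standard normal distribution function. Define $p_{\rm Sh}<1/2$ by $1-h(p_{\rm Sh})=R$. For a random linear code of rate $R$, the error probability at $p_{\rm Sh}+x\sqrt{p_{\rm Sh}(1-p_{\rm Sh})/N}$ tends to $\Phi(x)$, and no code does better [3], [4].

### C. Problem Formulation and Relevant Work

Hassani, Mori, Tanaka and Urbanke [1] determined how the error probability of polar codes depends on a fixed rate below capacity, and compared the polar and RM rules for choosing rows. They set aside the regime in which the rate approaches capacity. In that regime polar codes scale much more slowly than random codes [2]. RM codes have been conjectured to have a transition as sharp as that of random codes; see [11], [12].

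RM codes achieve capacity on the erasure channel [5] and on all binary memoryless symmetric (BMS) channels [6], [7]. Pfister's recent proof [9] gives a gap to capacity of $O(\log m/\sqrt m)$. On the erasure channel the gap is now known to be $N^{-1/2+o(1)}$ [14].

On the BSC, the theorem of Tillich and Zémor [10] bounds the width of the transition by $N^{-1/4+o(1)}$. Hassani, Kudekar, Ordentlich, Polyanskiy and Urbanke [11] improved this to $N^{-1/2+o(1)}$ by bounding the number of light codewords. Here we determine the width exactly, together with the shape of the transition.

We use the entropic polynomial Freiman–Ruzsa theorem [16]. It was first applied to RM codes by Abbe, Sandon, Shashkov and Viazovska [15], who studied the layer entropies introduced in [13]. We apply it to a different object, the top form of the difference of two replicas.

Section II states the results and Section III proves them. Section IV discusses the position of the transition. The Appendix contains a combinatorial theorem used in Section III. Logarithms are in base 2.

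## II. Main Results

**Theorem 1.** Let $p_m$ satisfy $P_e(p_m)=1/2$. For every fixed real $x$,
$$\lim_{m\to\infty}P_e\Big(p_m+x\sqrt{p_m(1-p_m)/N}\Big)=\Phi(x).$$
More precisely, at each of these crossover probabilities, the error event and the event $\{|z|>Np_m\}$ differ by an event of probability $o(1)$. Moreover, $p_m=p_{\rm Sh}+o(m^{-1/2})$.

*Discussion:* On typical noise, whether ML decoding succeeds depends only on the number of errors, up to $o(\sqrt N)$ errors. All of the width of the transition comes from the fluctuation of that number. The reason is the following property.

**Theorem 2.** Let $p=p_{\rm Sh}+o(m^{-1/2})$, and let $z,z'$ be the noise and a replica for $\mathrm{RM}(r,m)$. For every $\varepsilon>0$,
$$\lim_{m\to\infty}\mathbb P\big(0<|z+z'|\le(2p(1-p)-\varepsilon)N\big)=0.$$

*Discussion:* Independent noise vectors are at distance about $2p(1-p)N$. Theorem 2 excludes every nonzero distance below this, including linear ones.

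Its proof uses codes that lie between two consecutive RM codes. For a linear code, put $\mu_i=\mathbb P(X_i=1\mid Y_{\sim i})$, where $Y_{\sim i}$ omits the $i$th output. For a transitive code, $M(p)=4\,\mathbb E\mu_i(1-\mu_i)$ does not depend on $i$, and it is nondecreasing in $p$.

**Theorem 3.** Fix $\eta>0$ and let $m$ be large. Let $\mathcal C$ be any linear code with $\mathrm{RM}(r-1,m)\subseteq\mathcal C\subseteq\mathrm{RM}(r,m)$, of rate $R(\mathcal C)$. If $1-h(p)\ge R(\mathcal C)+\eta/\sqrt m$, then $M(p)\le1/N$. Consequently $H(X\mid Y)=O(m)$, and the block error probability is at most $N^{-0.4}$.

*Discussion:* Consecutive RM codes differ in rate by $\Theta(m^{-1/2})$. It is essential for us that the gap in Theorem 3 is an arbitrarily small fraction of this difference.

## III. Proof of the Main Results

### A. Preliminaries

Constants in $O(\cdot)$, $\lesssim$ and $\asymp$ depend only on $R_0$ and on the $\eta$ or $\varepsilon$ of the theorem being proved. We take $m$ large. All crossover probabilities below stay in a compact subinterval of $(0,1/2)$. We write $p*q=p(1-q)+q(1-p)$.

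We have $r=m/2+O(\sqrt m)$, so the minimum distance exceeds $N^{0.45}$. For $|r'-r|,|n-m|\le\sqrt m+2$, the rates $R(r',n)$ are bounded away from 0 and 1, and
$$R(r',n-1)-R(r',n)=2^{-n}\binom{n-1}{r'}\asymp m^{-1/2}.\tag1$$
Changing $r'$ by one also changes the rate by $\Theta(m^{-1/2})$.

For a code $\mathcal D$, let $\mathcal D(A)$ be its subcode supported in $A$. For $A\subseteq\mathbb F_2^n$, let $\mathrm{rk}_j(A)$ be the dimension of the restriction of $\mathrm{RM}(j,n)$ to $A$. Averaging over the translates of an information set, and duality, give respectively
$$\mathrm{rk}_j(A)\ge R(j,n)|A|,\qquad \mathrm{rk}_{n-j-1}(A)=|A|-\dim\mathrm{RM}(j,n)(A).\tag2$$

Suppose that coordinate $j$ has crossover probability $p_j$, and let $\beta_j=\log\frac{1-p_j}{p_j}$. Define
$$F(z)=-\log\mathbb P(z\mid z+\mathcal C)=\log\sum_{c\in\mathcal C}2^{-\sum_j\beta_jc_j(1-2z_j)}.\tag3$$
Then $\mathbb EF=H(X\mid Y)$. The function $F$ is increasing in $z_j$, with increment at most $2\beta_j$.

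Since $H(Y_i\mid Y_{\sim i})=\mathbb Eh(p_i*\mu_i)$ and $H(X\mid Y)=\dim\mathcal C+\sum_jh(p_j)-H(Y)$, differentiation gives
$$\frac{\partial H(Y)}{\partial p_i}\lesssim\mathbb E(1-2\mu_i)^2,\qquad \frac{\partial H(X\mid Y)}{\partial p_i}\lesssim\mathbb E\mu_i(1-\mu_i).\tag4$$

**Fact 4** (consequence of [9, Theorem 1.1]). There is an absolute constant $C_0$ with the following property for large $n$. An RM code of length $2^n$ whose rate is at least $C_0\log n/\sqrt n$ below the capacity of a BMS channel has block error probability at most $2^{-3n}$.

Let $E_\lambda$ be a random set containing each $i$ independently with probability $\lambda_i$. The next lemma is a form of Samorodnitsky's inequality [17].

**Lemma 5.** Let $X$ be any random word of a linear code $\mathcal D$ of length $n$. For $y\in\mathbb F_2^n$ and $\lambda\in(0,1]^n$,
$$H(X)\le\mathbb E\dim\mathcal D(E_\lambda)+\sum_i\mathbb P(X_i\ne y_i)\log\frac1{2^{\lambda_i}-1}.$$

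*Proof.* Put $t_i=2^{\lambda_i}-1$. By the Gibbs inequality, it suffices to show that $\log\sum_{x\in\mathcal D+y}\prod_it_i^{x_i}\le\mathbb E\dim\mathcal D(E_\lambda)$.

For weights in $[0,1]$, the product has nonnegative Fourier coefficients. So its sum over a coset of a linear code is at most its sum over the code, and we may take $y=0$. As a function of one weight, the sum is $Z_0(1+t_i\rho)$, and the same observation gives $\rho\in[0,1]$. By concavity in $\rho$, we have $1+t_i\rho\le(1+\rho)^{\lambda_i}$. Hence replacing $t_i$ by a Bernoulli$(\lambda_i)$ weight does not decrease the expected logarithm. After all weights are replaced, the sum is $|\mathcal D(E_\lambda)|$. ∎

The following is a transportation inequality of Marton's type [18] for monotone functions.

**Lemma 6.** Let $f$ be increasing on $\{0,1\}^N$ with increments at most $b$, and let $\theta>0$. Let $\pi$ be a product law with biases $p_j$. Let $\pi^+$ and $\pi^-$ be product laws with biases at least $p_j+\theta b$ and at most $p_j-\theta b$, respectively. For every law $Q$,
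$$\mathbb E_{\pi^-}f-D(Q\|\pi)/\theta\le\mathbb E_Qf\le\mathbb E_{\pi^+}f+D(Q\|\pi)/\theta.$$

*Proof.* By the variational formula for divergence, it suffices to show that $\theta^{-1}\log\mathbb E_\pi2^{\pm\theta f}\le\pm\mathbb E_{\pi^\pm}f$. For one variable with increment $\Delta$, Hoeffding's lemma bounds the left side by $\pm\mathbb E_\pi f+\theta b\Delta$, which suffices. The function $\pm\theta^{-1}\log\mathbb E[2^{\pm\theta f}\mid z_1]$ is again increasing with increment at most $b$. Induction on $N$ completes the proof. ∎

**Lemma 7.** Let $A,B$ be random vectors over $\mathbb F_2$ such that $A$, $B$ and $Z=A+B$ all have entropy $h_0$, and $I(A;B)\le\Delta$. There is a subspace $\mathcal B$, determined by $Z$, with
$$H(A\bmod\mathcal B\mid Z)\le66\Delta,\qquad\mathbb E\dim\mathcal B\le h_0+66\Delta.$$

*Proof.* For independent copies, let $d[P;P']=H(P+P')-\frac12H(P)-\frac12H(P')$. We use two results of [16].

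- Lemma A.2: the mean of $d[(A\mid Z=u);(B\mid Z=u)]$ over $u$ is at most $3I(A;B)+2H(Z)-H(A)-H(B)$.
- Theorem 1.8: for any $P,P'$ there is a subspace $\mathcal B$ whose uniform variable $U$ satisfies $d[P;U]\le11\,d[P;P']$.

Now $d[P;U]=H(P\bmod\mathcal B)+\frac12(\dim\mathcal B-H(P))$. This is at least half of each of $H(P\bmod\mathcal B)$ and $\dim\mathcal B-H(P)$. Apply these facts for each $u$ and average. ∎

### B. Proof of Theorem 3

We first describe the idea. If the theorem fails, there is a noise level at which the code is partly decodable and $M$ varies slowly. We show that nearly every bit is then either known or completely unknown. The set of unknown bits has nearly minimal rank, and so it has a short description. But in a transitive code, a set with a short description cannot single out the unknown bits.

The code $\mathcal C$ is translation invariant, because translation does not change top forms. The last two claims of the theorem follow from the first. Indeed,
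$$H(X\mid Y)\le Nh(M/2),\qquad\mathbb P(z\ne z')\le\mathbb E|z+z'|/N^{0.45}\le MN^{0.55},$$
and ML decoding is at least as good as guessing $z'$.

Let $p_1<p_2$ have capacities $R(\mathcal C)+\eta/\sqrt m$ and $R(\mathcal C)+\eta/(2\sqrt m)$. Suppose that $M(p_1)>1/N$. Put
$$\ell=\lceil7\log m\rceil,\qquad\zeta=\log m/\sqrt m,\qquad\delta=m^{-3}.$$

**Lemma 8.** $1-M(p_2)\gtrsim1/\log m$.

*Proof.* We use the subspace averaging of [8]. Choose $p_3$ with capacity $R(r-1,m+\ell)-m^{-1/2}$, so that $0<p_3-p_2\lesssim\zeta$. Send $\mathrm{RM}(r-1,m+\ell)$ over $\mathrm{BSC}(p_3)$. The rate exceeds capacity by $m^{-1/2}$, so $H(X_0\mid Y_{\sim0})\ge m^{-1/2}$. Hence every estimate of $X_0$ from $Y_{\sim0}$ errs with probability at least $m^{-0.6}$.

For a linear subspace $V$ of dimension $m$, let $d_V=(-1)^{X_0}\mathbb E[(-1)^{X_0}\mid Y_{V\setminus0}]$. This is a function of the noise on $V\setminus0$. Its mean and its second moment both equal $u=1-M_0(p_3)$, where $M_0$ refers to $\mathrm{RM}(r-1,m)$.

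A nonempty set of nonzero points lies in a uniform $V$ with probability at most $2^{-\ell}$. Fourier expansion and Cauchy–Schwarz show that the average of $d_V$ over $V$ has variance at most $2^{-\ell}u$. The sign of the averaged estimate therefore errs with probability at most $2^{-\ell}/u$. Thus $u\le m^{-6}$.

Return to $\mathcal C$. Revealing the coset of $\mathrm{RM}(r-1,m)$ shows that $1-M(p_3)\le u$. At $p_3$ we therefore have $N-H(Y)\le\sum_i(1-H(Y_i\mid Y_{\sim i}))\lesssim Nu$. By (4), at $p_2$ we have
$$N-H(Y)\lesssim Nu+N\zeta(1-M(p_2)).$$
The left side is at least $N-\dim\mathcal C-Nh(p_2)=\eta N/(2\sqrt m)$. ∎

The function $\ln M$ increases by at most $m$ on $[p_1,p_2]$, an interval of length $\asymp m^{-1/2}$. By averaging, there is $p\in[p_1+\delta,p_2]$ such that, with $a=M(p)>1/N$,
$$M'(p)\le m^2a,\qquad M(p)-M(p-\delta)\le m^2\delta a.\tag5$$
We work at this $p$. Define
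$$\omega_i=\min(\mu_i,1-\mu_i),\qquad\varphi(\omega)=h(p*\omega)-h(p),\qquad U_i=\mu_i+m^{-2}\xi_i,$$
where the $\xi_i$ are independent standard normal variables. Note that $\mathbb E\omega_i\asymp a$. The event $|U_i-\mu_i|>1/m$ has probability at most $2e^{-m^2/2}$, and its contribution is negligible in every estimate below.

**Lemma 9.** On average over affine subspaces $V$ of codimension $\ell$,
$$H(X_V\mid U_V)/|V|\ge\mathbb E\varphi(\omega_i)-O(a/m).$$

*Proof.* Let $\mu_i^j$ be the posterior mean of $X_i$ given all outputs except $Y_i$ and $Y_j$. Put $\chi=\sum_{j\ne i}\mathbb E(\mu_i-\mu_i^j)^2$. Erasing each output with probability $2s$ raises $M$ by $8s\chi+O_N(s^2)$. Filling the erasures with fair coins produces $\mathrm{BSC}(p*s)$. Hence $\chi\le M'(p)\le m^2a$.

We have
$$
\begin{aligned}
H(X_V\mid U_V)&\ge I(X_V;Y_V\mid U_V,Y_{V^c})\ge H(Y_V\mid U_V,Y_{V^c})-|V|h(p)\\
&\ge\sum_{j\in V}\big[H(Y_j\mid Y_{\sim j})-h(p)-I(Y_j;U_V\mid Y_{\sim j})\big].
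\end{aligned}
$$
The first two terms in the bracket give $\mathbb E\varphi(\omega_j)$. The variables $\mu_j$ and $\mu_i^j$ are functions of $Y_{\sim j}$. The formula for the divergence between Gaussians therefore gives
$$I(Y_j;U_V\mid Y_{\sim j})\lesssim m^4\sum_{i\in V\setminus j}\mathbb E(\mu_i-\mu_i^j)^2.$$
Given $j\in V$, each other point lies in $V$ with probability at most $2^{-\ell}$. The average loss per coordinate is $O(m^42^{-\ell}\chi)=O(a/m)$. ∎

**Lemma 10.** Let $G=\{i:|U_i-1/2|\le1/4\}$, $\gamma=\mathbb P(i\in G)$ and $r'=m-r-\ell-1$. Then $\gamma=(1+O(\zeta))a$,
$$\mathbb E[\omega_i;\,i\notin G]+\mathbb E[(1-2\omega_i)^2;\,i\in G]\lesssim\zeta a,\tag6$$
and
$$\mathbb E\,\mathrm{rk}_{r'}(G)\le(R(r',m)+m^{-0.4})\gamma N.\tag7$$

*Proof.* The word $X_V$ lies in $\mathcal D=\mathrm{RM}(r,m-\ell)$. By (1) and Fact 4 for the erasure channel, there is $\lambda_0=h(p)-O(\zeta)$ with $\mathbb E\dim\mathcal D(E_{\lambda_0})\le1/|V|$. Adding a point to a set raises the dimension by at most one. So, if all $\lambda_i\ge\lambda_0$,
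$$\mathbb E\dim\mathcal D(E_\lambda)\le1/|V|+\sum_i(\lambda_i-\lambda_0).$$

Apply Lemma 5 conditionally on $U_V$, with
$$y_i=1\{U_i>1/2\},\qquad2^{\lambda_i}-1=\max\Big(2^{\lambda_0}-1,\frac{u_i}{1-u_i}\Big),\qquad u_i=\min(U_i,1-U_i).$$
Given $(\mu_i,U_i)$, coordinate $i$ contributes $\psi(\omega_i)+O(\zeta\omega_i)$ to the bound. Here $\psi(\omega)=h(\omega)-h(p)$ on $[\omega_*,1/2]$, where $\omega_*=1-2^{-h(p)}<1/2$, and $\psi$ is linear on $[0,\omega_*]$ with $\psi(0)=0$. To check the error term, note that $\lambda_i=\lambda_0$ when $\omega_i\le\omega_*/2$. For larger $\omega_i$, the contribution is Lipschitz in $U_i$ and $\lambda_0$.

On $[\omega_*,1/2]$ we have $\varphi-\psi=h(p*\omega)-h(\omega)\gtrsim(1-2\omega)^2$. On $[0,\omega_*]$, concavity of $\varphi$ gives $\varphi-\psi\gtrsim\omega$. Comparison with Lemma 9 yields
$$\mathbb E\,\omega_i(1-2\omega_i)^2\lesssim\zeta a.$$
This proves (6). It also gives $\gamma=(1+O(\zeta))a$ and $\mathbb E\varphi(\omega_i)=(1-h(p))\gamma+O(\zeta a)$.

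Now apply Lemma 5 with $\lambda_i=1$ on $G$ and $\lambda_i=\zeta$ elsewhere. For fixed $G$, let $f(\lambda)=\mathbb E\dim\mathcal D((G\cap V)\cup E_\lambda)$ for scalar $\lambda$. This function is convex, because $\dim\mathcal D(\cdot)$ is supermodular. Also $f(\lambda_0)\le|G\cap V|+1/|V|$. Hence $f(\zeta)\le f(0)+O(\zeta)(|G\cap V|+1/|V|)$. Together with (6), this gives
$$H(X_V\mid U_V)\le\mathbb E\dim\mathcal D(G\cap V)+O(\zeta\log m)\,a|V|.$$

A word of $\mathcal D$ on $V$, extended by zero, has degree at most $r+\ell$. Sum over the translates of $V$, average over their direction, and use Lemma 9. We obtain
$$\mathbb E\dim\mathrm{RM}(r+\ell,m)(G)\ge(1-h(p)-O(\zeta\log m))\gamma N.$$
Since $1-h(p)=R(r+\ell,m)+O(\zeta)$, the identity in (2) gives (7). ∎

By (7) and Theorem 13 in the Appendix, there are independent auxiliary randomness $S$ and a set $A=A(G,S)$ with
$$H(A\mid S)\lesssim m^{-10}aN,\qquad\mathbb E|A\triangle G|\lesssim m^{-c_0}aN,\qquad c_0=1/2500.\tag8$$

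Write $Y$ as the output $\widetilde Y$ of $\mathrm{BSC}(q)$ passed through $\mathrm{BSC}(\delta)$, so that $p=q*\delta$. We compute in two ways the value of revealing $\widetilde Y$ on $A$. Let
$$J=I(X;\widetilde Y_A\mid Y,\xi,S).$$

Suppose that $X_i\ne Y_i$ has conditional probability $v$, given $Y$ and possibly $\widetilde Y_{\sim i}$. Then $\widetilde Y_i\ne Y_i$ has conditional probability $\delta k(v)$, where $k(v)=(1-v)\frac q{1-p}+v\frac{1-q}p$. The information that $\widetilde Y_i$ gives about $X_i$ is
$$\iota(v)=h(\delta k(v))-(1-v)h(\delta k(0))-vh(\delta k(1)).$$
It satisfies $\iota(0)=\iota(1)=0$ and $-\iota''\asymp\delta$. Let $\iota_i=\iota(\mathbb P(X_i\ne Y_i\mid Y))$. If $\mu_i=1/2$, then $\iota_i=\iota(p)\asymp\delta$. Thus (6) and Cauchy–Schwarz give
$$\mathbb E|\iota_i-\iota(p)1\{i\in G\}|\lesssim\delta\sqrt\zeta\,a.\tag9$$

*Lower bound on $J$.* Given $Y,\xi,S$, the set $A$ is fixed, and the $\widetilde Y_i$ are conditionally independent given $X$. By the chain rule, each $i\in A$ contributes at least the information that $\widetilde Y_i$ gives about $X_i$ after $\widetilde Y_{\sim i}$ is revealed. Revealing $\widetilde Y_{\sim i}$ changes $\mu_i$ by $(M(p)-M(q))/4$ in mean square, and $v$ is a Lipschitz function of $\mu_i$ and a martingale. By (5) and $|\iota''|\lesssim\delta$,
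$$J\ge\mathbb E\sum_{i\in A}\iota_i-O(\delta aN/m).\tag{10}$$

*Upper bound on $J$.* For a fixed set $\alpha$, transitivity gives $H(X\mid Y,\widetilde Y_\alpha)\ge H(X\mid Y)-|\alpha|\,\mathbb E\iota_i$. Let $F_\alpha$ be the function (3) for crossover probability $q$ on $\alpha$ and $p$ elsewhere. Since $A$ is determined by $Y,\xi,S$, the entropy $H(X\mid Y,\widetilde Y_A,\xi,S)$ is the mean of $F_A$ at the corresponding noise.

Conditioning on $(S,A)$ moves the law of the noise by a mean divergence of at most $H(A\mid S)$. Apply the lower bound of Lemma 6 with $\theta=m^{-5}$. Choose $\pi^-$ by multiplying every $\beta_j$ by a common factor $1+O(\theta)$. Let $F_\alpha^-$ be the function (3) for these new parameters. Then:

- $F_\alpha\ge F_\alpha^-/(1+O(\theta))$, because $\sum x^t\le(\sum x)^t$ for $t\ge1$;
- $\mathbb E_{\pi^-}F_\alpha^-\ge H(X\mid Y,\widetilde Y_\alpha)-O(\theta aN)$, by (4);
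- all of these entropies are at most $Nh(a/2)\lesssim maN$.

Therefore
$$J\le\mathbb E|A|\,\mathbb E\iota_i+O(\theta maN)+H(A\mid S)/\theta\le\mathbb E|A|\,\mathbb E\iota_i+O(\delta aN/m).\tag{11}$$

Combine (8)–(11) and divide by $\iota(p)\gamma N$. The result is $1\le\gamma+O(m^{-c_0})$. Hence $M(p)\ge1-O(m^{-c_0})$, which contradicts Lemma 8. This proves Theorem 3. ∎

### C. Proof of Theorem 2

We again begin with the idea. If $c=z+z'$ is nonzero and too light, its top form is far from uniform. Affine invariance then yields many linear functionals of the top form that carry almost no entropy. Adding them as parity checks lowers the rate by $\Omega(m^{-1/2})$, yet leaves the decoder confused. This contradicts Theorem 3.

Suppose that the theorem fails along a subsequence. By a dyadic decomposition, there is $a\ge N^{-0.55}$ such that the event
$$aN\le|c|\le\min\{2a,\;2p(1-p)-\varepsilon\}N$$
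has probability $\gtrsim1/m$. Let $Q$ be the law of $(z,z')$ conditioned on this event. It is affine invariant and exchangeable. Each marginal is at most $2^\kappa\pi_p$, where $\kappa=O(\log m)$. In particular,
$$\mathbb ED(Q_{z\mid c}\|\pi_p)=I(c;z)+D(Q_z\|\pi_p)\le H(c)+\kappa.\tag{12}$$

Let $T_\ell$ be the top form of the restriction of $c$ to an affine subspace of codimension $\ell$. Put $x_\ell=H(T_\ell)/\binom{m-\ell}r$.

**Lemma 11.** There is $\ell\in[m^{1/3},\sqrt m]$ with $x_\ell\lesssim a$ and $x_\ell\le1-c_1$, for a constant $c_1>0$.

*Proof.* Put $e_\ell=H(c_V)/|V|$ for $V$ of codimension $\ell$, and put $R_\ell=R(r,m-\ell)$. The restrictions of $c$ to two parallel hyperplanes of a subspace have the same top form. Their mutual information is at least its entropy. By (1), this says that
$$e_\ell-e_{\ell-1}\ge x_\ell(R_\ell-R_{\ell-1}).$$
Sum up to $L=\lfloor\sqrt m\rfloor$. The increments of $R_\ell$ are $\asymp m^{-1/2}$, so some $\ell\in[m^{1/3},L]$ satisfies
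$$x_\ell\le(1+o(1))\frac{e_L-e_0}{R_L-R},\qquad\text{where }R_L-R\asymp1.\tag{13}$$

Let $V$ have codimension $L$. Apply Lemma 5 with $y=0$ and the constant $\lambda_i=(1-R_L)/2$. Fact 4 gives $e_L\lesssim a$, which proves the first bound.

Divergence from a product law is superadditive over the translates of $V$. So (12) gives $I(c_V;z_V)/|V|\le e_0+\kappa/N$, and hence
$$e_L-e_0\le H(z'_V\mid z_V)/|V|+\kappa/N.$$

The words $z_V$ and $z'_V$ lie in the same coset of $\mathrm{RM}(r,m-L)$. Reveal each bit of $z'_V$ independently with probability $s$. This produces a BMS channel of capacity $1-(1-s)h(p)$. By Fact 4, we can take $s=(R_L-R)/h(p)+o(1)$ so that the coset and the revealed bits determine $z'_V$, except with $Q$-probability at most $2^\kappa|V|^{-3}$. Thus
$$H(z'_V\mid z_V)\le s|V|\,H(z'_i\mid z_i)+O(1).$$
The bits $z_i,z'_i$ have biases $p+o(1)$, and they differ with probability at most $2p(1-p)-\varepsilon$. Hence $H(z'_i\mid z_i)\le h(p)-\Omega(1)$. Substitution in (13) proves the second bound. ∎

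Let $T$ be the top form of $c$. It lies in the space $\Lambda$ spanned by the monomials of degree $r$, and $\dim\Lambda\asymp N/\sqrt m$.

**Lemma 12.** There is a constant $\eta>0$ with the following property. For every small fixed $\tau>0$, there are a function $Z$ of $c$ and a space $\mathcal L=\mathcal L(Z)$ of linear functionals on $\Lambda$ such that
$$Q(\dim\mathcal L\ge\eta N/\sqrt m)\gtrsim1,\qquad H(\mathcal L(T)\mid Z)\lesssim\frac{\tau aN}{\sqrt m},\qquad H(Z)\le C_\tau\frac{aN}{m^{7/6}}.$$
Here $\mathcal L(T)$ denotes the values of these functionals at $T$. Only $C_\tau$ depends on $\tau$.

*Proof.* Take $\ell$ from Lemma 11, and let $n=\lfloor(\ell+2)/2\rfloor$. Name the variables $u_1,\dots,u_n$, $v_1,\dots,v_n$ and $y\in\mathbb F_2^{m-\ell-2}$. If one variable is left over, set it to zero. Write
$$T=T_\emptyset(y)+\sum_iu_iT_i(y)+\sum_jv_jT'_j(y)+\sum_{i,j}u_iv_jD_{ij}(y)+\cdots.$$
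Each $D_{ij}$ lies in a space of dimension $d=\binom{m-\ell-2}{r-2}\asymp\binom{m-\ell}r$. Top forms transform under linear substitutions as elements of the exterior algebra. Hence the law of the matrix $(D_{ij})$ is invariant under invertible row and column operations.

The tuple $(T_\emptyset,T_i,T'_j,D_{ij})$ has the law of $T_\ell$, so its entropy is $O(ad)$. Permutations of the variables act transitively on its monomials. Shearer's inequality therefore gives
$$H(D_{ij}\mid T_\emptyset,T_i,T'_j)\le x_\ell d\le(1-c_1)d.$$

Let $K^2E_K$ be the entropy of a $K\times K$ submatrix. The preceding bounds give
$$E_K\lesssim ad,\qquad E_K\le(1-c_1)d+O(d/K).$$
Also $E_{2K}\le E_K$, by subadditivity. By pigeonhole along successive doublings, there is $K$, bounded in terms of $\tau$, with
$$E_K\le(1-c_1/2)d,\qquad E_K-E_{2K}\lesssim\tau ad.$$

Cut the matrix into $K\times K$ blocks $P_{\alpha\beta}$, $1\le\alpha,\beta\le n'=\lfloor n/K\rfloor$. Each block has entropy $h_0=K^2E_K$. So does the sum of two distinct blocks in one block row or one block column. Put $\Delta=4K^2(E_K-E_{2K})\lesssim\tau K^2ad$. Then
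$$H(P_{12}\mid P_{11},P_{22})\ge h_0-\Delta.$$

The pair $(P_{12},P_{11}+P_{12})$ has the law of $(P_{12},P_{11})$, and its sum is $Z_1=P_{11}$. Lemma 7 gives a subspace $\mathcal B=\mathcal B(Z_1)$ with $\mathbb E\dim\mathcal B\le h_0+66\Delta$. Writing bars for reduction modulo $\mathcal B$, it also gives $H(\bar P_{12}\mid Z_1)\le66\Delta$. Now
$$
\begin{aligned}
h_0&\ge H(P_{12}+P_{22}\mid Z_1)\\
&\ge H(\bar P_{12}+\bar P_{22}\mid Z_1)+H(P_{12}\mid P_{22},\bar P_{12},Z_1)\\
&\ge\big[H(\bar P_{22}\mid Z_1)-66\Delta\big]+\big[h_0-67\Delta\big].
\end{aligned}
$$
Thus $H(\bar P_{22}\mid Z_1)\le133\Delta$. By symmetry, the same bound holds for every block with $\alpha,\beta\ge2$.

These blocks consist of $w=(n'-1)^2K^2d$ monomial coefficients of $T$. Let $\mathcal L_1$ be spanned by the functionals on one such block that vanish on $\mathcal B$. For small $\tau$ and a constant $c_2>0$,
$$\mathbb E\dim\mathcal L_1\ge c_2w,\qquad H(\mathcal L_1(T)\mid Z_1)\lesssim\tau aw,\qquad H(Z_1)\lesssim K^2aw/n^2.$$

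Note that $w\lesssim n^22^{-\ell}\dim\Lambda=o(\dim\Lambda)$. Repeat the construction under $s=\lfloor c_2\dim\Lambda/(2w)\rfloor$ permutations of the $m$ variables, obtaining $(Z_i,\mathcal L_i)$ for $i\le s$. For uniform random permutations, the $w$ monomials of one copy meet those of earlier copies in at most $sw^2/\dim\Lambda\le c_2w/2$ places on average. Fix permutations for which the total overlap is at most $c_2sw/2$.

Let $Z=(Z_i)_{i\le s}$ and $\mathcal L=\sum_i\mathcal L_i$. Then $\mathbb E\dim\mathcal L\ge c_2sw/2$, while always $\dim\mathcal L\le sw\asymp N/\sqrt m$. This gives the first claim. The other two follow by subadditivity and $n\gtrsim m^{1/3}$. ∎

Condition $Q$ further on the event $\dim\mathcal L\ge\eta N/\sqrt m$. This event depends only on $Z$ and has probability $\gtrsim1$. So exchangeability, the bound $\kappa=O(\log m)$, inequality (12), and the entropy bounds of Lemma 12 all persist, up to constants. Define
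$$\mathcal C_Z=\{f\in\mathrm{RM}(r,m):\mathcal L\text{ vanishes on the top form of }f\}.$$
This code contains $\mathrm{RM}(r-1,m)$ and has rate at most $R-\eta/\sqrt m$.

Let $\delta=\eta_1/\sqrt m$ and $p'=p*\delta+2\delta\log\frac{1-p}p$. Choose the constant $\eta_1>0$, independently of $\tau$, so that $1-h(p')\ge R-\eta/(2\sqrt m)$. Add the same independent noise of law $\pi_\delta$ to $z$ and $z'$, obtaining $\hat z$ and $\hat z'=\hat z+c$. We estimate
$$\mathcal H=H(\hat z'\mid Z,\ \hat z'+\mathcal C_Z).$$

*Lower bound.* Given $c$, exchangeability makes $z_i$ a fair bit for every $i$ in the support of $c$. So the left side of (12) is $\gtrsim aN$, and hence $H(c)\gtrsim aN$.

The added noise keeps each bit with probability $1-2\delta$ and otherwise replaces it by a fair coin. Shearer's inequality for divergence from a product law gives
$$I(c;\hat z)\le\mathbb ED(Q_{\hat z\mid c}\|\pi_{p*\delta})\le(1-2\delta)(H(c)+\kappa).$$
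Thus $H(c\mid\hat z)\ge2\delta H(c)-\kappa\gtrsim aN/\sqrt m$. Given $\hat z$ and $Z$, knowing the coset of $\hat z'$ is equivalent to knowing $\mathcal L(T)$. Therefore
$$\mathcal H\ge H(c\mid\hat z)-H(Z)-H(\mathcal L(T)\mid Z)\gtrsim aN/\sqrt m,\tag{14}$$
once $\tau$ is fixed small enough.

*Upper bound.* Let $F_Z$ be the function (3) for $\mathcal C_Z$ on $\mathrm{BSC}(p')$. Entropy is at most cross-entropy, so $\mathcal H\le\mathbb EF_Z(\hat z')$. Given $Z$, the law of $\hat z'$ has mean divergence at most $H(Z)+\kappa$ from $\pi_{p*\delta}$. Apply Lemma 6 with $\theta=\delta$ and $\pi^+=\pi_{p'}$, and then Theorem 3. We obtain
$$\mathcal H\le O(m)+\frac{H(Z)+\kappa}\delta\lesssim m+C_\tau\,aN\,m^{-2/3}.$$
Since $aN\ge N^{0.45}$, this contradicts (14). Theorem 2 follows. ∎

### D. Proof of Theorem 1

For every fixed $\eta>0$, Theorem 3 gives $P_e\to0$ when capacity exceeds $R$ by $\eta/\sqrt m$. The strong converse [3] gives $P_e\to1$ when capacity falls short of $R$ by that amount. Hence $p_m=p_{\rm Sh}+o(m^{-1/2})$, and Theorem 2 applies at $p=p_m$.

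We work at this $p$, with $\beta=\log\frac{1-p}p$ and $F$ as in (3). Let $\partial_jF$ be the increment of $F$ in coordinate $j$, and let $v_j=\mathbb P(z'_j\ne z_j\mid z)$. From (3),
$$\partial_jF=\begin{cases}\log(1-v_j+v_j2^{2\beta}),&z_j=0,\\-\log(1-v_j+v_j2^{-2\beta}),&z_j=1.\end{cases}\tag{15}$$
In particular, $\partial_jF\asymp v_j$.

*Step 1: $F$ is either nearly zero or large.* Fix $b>0$ and let $g=\min(F,b+2\beta)$. Russo's formula and Cauchy–Schwarz give $\sum_j\mathbb E\partial_jg\lesssim(b+1)\sqrt N$. On $\{F\le b\}$ we have $\partial_jg=\partial_jF$. Hence $\mathbb E[|z+z'|;F\le b]=O_b(\sqrt N)$. Theorem 2 now gives
$$\mathbb P(z\ne z',\ F(z)\le b)\to0.\tag{16}$$
Since $\mathbb P(z'\ne z\mid z)=1-2^{-F}$, it follows that
$$\mathbb P(b_0\le F\le b)\to0\qquad\text{for all fixed }0<b_0<b.\tag{17}$$

If $F<1$, then $z$ is the leader of its coset. The probability that $z$ is the leader and $F>b$ is at most $2^{-b}$. So the error event differs from $\{F\ge1\}$ by probability $o(1)$, and $\mathbb P(F\ge1)\to1/2$.

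*Step 2: the increments of $F$ are nearly all equal.* Let $z''$ be a second replica. For every fixed $b$,
$$\mathbb P(z'=z'',F(z)\ge1)\le2^{-b}+\mathbb P(z\ne z',F(z')\le b)+\mathbb P(1\le F\le b).$$
By exchangeability, (16) and (17), the left side tends to zero.

Let $\nu_j=\mathbb P(z_j=1\mid z+\mathcal C)$, and let $\bar\nu$ be the average of the $\nu_j$. Then $\mathbb E|\bar\nu-p|\to0$, and
$$\frac1N\sum_j(\nu_j-p)^2=p(1-p)-\frac{\mathbb E[\,|z'+z''|\mid z+\mathcal C\,]}{2N}+(1-2p)(\bar\nu-p).$$
Apply Theorem 2 to $(z',z'')$. It shows that the expectation of the left side over $\{F\ge1\}$ tends to zero. When $\nu_j=p$, both cases of (15) equal $\beta$. On $\{F<1\}$, we have $v_j\le1-2^{-F}$, which tends to zero in probability by (17). Therefore
$$\frac1N\sum_j\mathbb E\big|\partial_jF-\beta1\{F\ge1\}\big|\to0.\tag{18}$$

*Step 3: $F$ is nearly a function of the weight.* Obtain $z^*$ from $z$ by exchanging a uniformly chosen 1 and a uniformly chosen 0. Then $z\vee z^*$ arises from either word by flipping a uniformly chosen zero. Also $|F(z)-F(z^*)|\le2\beta$, so (17) shows that $1\{F(z)\ge1\}=1\{F(z^*)\ge1\}$ with probability $1-o(1)$. By (18), $\mathbb E(F(z)-F(z^*))^2\to0$.

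The Poincaré inequality for the Bernoulli–Laplace chain [19] states that
$$\mathrm{Var}(F\mid|z|=k)\lesssim N\,\mathbb E[(F(z)-F(z^*))^2\mid|z|=k].$$
Hence
$$\mathbb E\,\mathrm{Var}(F\mid|z|)=o(N).\tag{19}$$

*Step 4: the threshold in the weight is sharp.* Put $f(k)=\mathbb P(F\ge1\mid|z|=k)$ and $u(k)=\mathbb E[F\mid|z|=k]$. Both are nondecreasing. In any window $|k-Np|\le A\sqrt N$ with $A$ fixed, each weight has probability $\gtrsim_AN^{-1/2}$. By (18), summing over the window,
$$\sum_k|u(k+1)-u(k)-\beta f(k)|=o(\sqrt N).$$

Fix $t>0$. Suppose that $f(k_0)$ is bounded away from zero for some $k_0=Np+O(\sqrt N)$. Then $u(k)=\Omega(\sqrt N)$ for $k\ge k_0+t\sqrt N/2$. By (19), some $k$ between $k_0+t\sqrt N/2$ and $k_0+t\sqrt N$ has conditional variance $o(N)$. Chebyshev's inequality and monotonicity give $f(k_0+t\sqrt N)\to1$. The same implication holds along subsequences.

We know that $\mathbb Ef(|z|)\to1/2$. By the central limit theorem and the implication just proved,
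$$f(Np-t\sqrt N)\to0,\qquad f(Np+t\sqrt N)\to1\qquad\text{for every }t>0.$$
So the error event differs from $\{|z|>Np_m\}$ by a set of $\pi_{p_m}$-probability $o(1)$. Neither event depends on the crossover probability, and the laws $\pi_{p_m+O(N^{-1/2})}$ are contiguous to $\pi_{p_m}$. The same statement therefore holds throughout the scaling window. The central limit theorem for $|z|$ completes the proof. ∎

## IV. The Position of the Threshold

Theorem 1 reduces the second-order analysis of an RM code on the BSC to the single number $p_m$. Combining it with the converse of [3], [4] gives
$$-o(N^{-1/2})\le p_{\rm Sh}-p_m\le o(m^{-1/2}).$$
RM codes attain the normal approximation on the BSC if and only if the upper bound can be improved to $o(N^{-1/2})$. We have not proved this.

The obstacle is the case left open by Theorem 2. Decoding might fail slightly before the Shannon limit, with the replica at distance $(2p(1-p)-o(1))N$ from the true noise. The top form of the difference may then be nearly uniform, and Lemma 11 gives no information. By Theorem 2, this is the only way in which RM codes can fall short of random codes at second order.

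## Appendix

The next theorem says that a set of nearly minimal rank can be recovered approximately from a sparse sample. The standard-monomial argument and the closure bound in its proof are known devices; see [20], [21].

**Theorem 13.** Let $r'=m/2+O(\sqrt m)$. Let $G\subseteq\mathbb F_2^m$ be a random set with $\mathbb P(i\in G)=\gamma\gtrsim1/N$ for all $i$, and suppose that (7) holds. Then there are randomness $S$, independent of $G$, and a set $A=A(G,S)$ such that
$$H(A\mid S)\lesssim m^{-10}\gamma N,\qquad\mathbb E|A\triangle G|\lesssim m^{-1/2500}\gamma N.$$

*Proof.* Split the variables into $t=125$ groups of nearly equal size. Fix one group $x$, of size $k$. Let $u$ denote the other variables, and let $G_u\subseteq\mathbb F_2^k$ be the fiber of $G$ above $u$. We first show that
$$\mathrm{rk}_{r'}(G)\ge\sum_u\mathbb E_j\,\mathrm{rk}_j(G_u),\qquad j=r'-\mathrm{Bin}(m-k,1/2).\tag{20}$$

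Order the monomials in $x$ compatibly with degree. Call a monomial $\sigma$ *standard* for $u$ if its restriction to $G_u$ is not in the span of earlier monomials. Then $\mathrm{rk}_j(G_u)$ counts the standard monomials of degree at most $j$. Let $A_\sigma$ be the set of $u$ for which $\sigma$ is standard.

For each $\sigma$, choose $\mathrm{rk}_{r'-\deg\sigma}(A_\sigma)$ polynomials $g(u)$ of degree at most $r'-\deg\sigma$ that are independent on $A_\sigma$. The products $\sigma(x)g(u)$ are independent on $G$. Indeed, in a nontrivial relation take the last $\sigma$ that occurs, and a point $u\in A_\sigma$ at which its coefficient is nonzero. This contradicts standardness. Applying (2) to each $A_\sigma$ gives (20).

We have $\mathbb E_jR(j,k)=R(r',m)$, and every excess $\mathrm{rk}_j(G_u)-R(j,k)|G_u|$ is nonnegative. By (7) and (20), the expected total excess, averaged over $j$, is at most $m^{-0.4}\gamma N$.

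Consider the degrees
$$j=k/2-y\sqrt k/2,\qquad\sqrt{0.2\ln m}\le y\le\sqrt{0.2\ln m}+1.$$
By Stirling's formula, these have $R(j,k)=m^{-0.1+o(1)}$. Since $k\le m-k$, they have total probability at least $m^{-0.1-o(1)}$. So for one such $j$, with $\rho=R(j,k)$ and $\alpha=m^{-0.2+o(1)}$,
$$\mathbb E\sum_u\mathrm{rk}_j(G_u)\le(1+\alpha)\rho\gamma N.\tag{21}$$
Choose such a degree for each group.

For a subset $B$ of a fiber, let $\mathrm{cl}(B)$ be the common zero set of the polynomials of degree at most $j$ that vanish on $B$. It has the same rank as $B$, so (2) gives
$$|\mathrm{cl}(B)|\le\mathrm{rk}_j(B)/\rho.\tag{22}$$
If $S$ contains each point independently with probability $b$, then
$$\mathbb E|B\setminus\mathrm{cl}(B\cap S)|\le\mathrm{rk}_j(B)/b.\tag{23}$$
Indeed, $\mathbb E\,\mathrm{rk}_j(B\cap S)$ is concave in $b$, and its derivative is at least the left side of (23).

Put $L=m^{1/2500}$. For the $s$th group, draw an independent sample $S_s$ of its values, of density $L\rho\le m^{-0.09}$. Let $G^0=G$. Obtain $G^s$ from $G^{s-1}$ by replacing each fiber in the $s$th direction with the closure of its intersection with $S_s$. The set $G^{s-1}$ is independent of $S_s$.

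Apply (23) to the fibers of $G\cap G^{s-1}$, and use (21). This gives
$$\mathbb E|G\setminus G^s|\le\mathbb E|G\setminus G^{s-1}|+(1+\alpha)\gamma N/L.$$
Next apply (22) to each fiber of $G$, together with the sampled points of $G^{s-1}\setminus G$ in that fiber. This gives
$$\mathbb E|G^s\setminus G|\le\alpha\gamma N+L\,\mathbb E|G^{s-1}\setminus G|.$$
Since $L^t=m^{0.05}$, the set $A=G^t$ satisfies $\mathbb E|A\triangle G|\lesssim\gamma N/L$.

Finally, given $S=(S_1,\dots,S_t)$, the set $A$ is determined by the restriction of $G$ to $S_1\times\dots\times S_t$. Each point lies in this product with probability at most $m^{-11}$. Hence $H(A\mid S)\le m^{-11}Nh(\gamma)\lesssim m^{-10}\gamma N$. ∎
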